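\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\f}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\del}{\partial}
\newcommand{\gu}{\mathfrak u}
\newcommand{\hu}{\hat{\mathfrak u}}
\newcommand{\gt}{\mathfrak t}
\newcommand{\tz}{\mathtt z}
\newcommand{\be}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
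\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\avg}[1]{\langle #1\rangle}

\begin{document}

\title{\bf Almost-periodic shock-free solutions for the compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global analytic solutions of the one dimensional non-isentropic Euler equations in a closed tube which are almost-periodic in time, with infinitely many rationally independent frequencies. They exist arbitrarily close to every analytic state of rest. As far as we know, they give the first infinite dimensional invariant tori for a genuinely nonlinear hyperbolic system of conservation laws. The proof combines a Newton scheme in characteristic coordinates with KAM reducibility, and draws its parameters from thin layers of entropy at a wall.
\end{abstract}

\tableofcontents

\section{Introduction}

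The subject of this paper is the existence of almost-periodic motions of an inviscid gas close to a state of rest.

For an isentropic, genuinely nonlinear gas there are no such motions: a non-constant space-periodic solution forms shocks \cite{Lax} and then decays to its mean \cite{GL}. When the entropy is not constant, sound is partly reflected by the entropy profile, and the reflections can compensate the steepening. This mechanism was found in weakly nonlinear models \cite{MRS,Pe}, for which numerical experiments show quasi-periodic attractors \cite{SR}. For the Euler equations themselves, Temple and Young \cite{TY} obtain time-periodic ``pure tones'', and raise the question whether there are almost-periodic classical solutions near them.

This is a small divisor problem. KAM theory gives quasi-periodic solutions for semilinear wave equations \cite{K,W}, for derivative wave equations \cite{BBP}, and for quasi-linear dispersive equations, see for instance \cite{BBM}. For linear Klein-Gordon equations with perturbations of top order, reducibility is proved in \cite{BFPT}.

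Solutions with infinitely many frequencies were first constructed with the help of a potential, used as an external parameter \cite{B96,Po,B05,CY,WY1}. Bernier, Gr\'ebert and Robert \cite{BGR} removed the potential for the nonlinear Schr\"odinger equation, and Bernier and Procesi \cite{BP} obtained tori of full dimension. Perturbed modified KdV and generalized Benjamin-Ono equations are treated in \cite{WY2,Hu}. The wave equations in this list are semilinear, and all the other equations have superlinear dispersion.

Our starting point is the work of Corsi, Montalto and Procesi \cite{CMP} on a forced quasi-linear Airy equation. At each Newton step they change the independent variables in the whole nonlinear equation. The change of variables preserves the differential structure and gives constant coefficients to the leading part of the linearized operator. That operator is then reduced as a small variation of the previous one. This allows them to work with analytic functions of infinitely many angles.

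Here we carry this idea over to gas dynamics. Two difficulties are new. The linear frequencies are asymptotically equally spaced, so dispersion gives no help. Moreover the equation is autonomous, and the frequencies can be moved only through the initial datum.

In the mass coordinate $x\in[0,L]$, the smooth motions of a gas between two walls solve
\begin{equation}\label{euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad s_t=0,\qquad u(t,0)=u(t,L)=0 .
\end{equation}
Here $u$ is the velocity, $p$ the pressure and $s$ the entropy. The specific volume $v=v(p,s)$ is a given real analytic function, and we assume
\begin{equation}\label{eos}
v_p<0,\qquad v_{ps}\neq0 .
\end{equation}
Every ideal polytropic gas satisfies \eqref{eos}.

A \emph{quiet state} is a solution $p=\bar p$, $u=0$, $s=\bar s(x)$ with $\bar p$ constant. Set $\bar\sigma^2=-v_p(\bar p,\bar s)$. The linearized equations have the solutions $(p,u)=(\cos(\bar\Omega_jt)P_j(x),\sin(\bar\Omega_jt)U_j(x))$, $j\in\N=\{1,2,\dots\}$, where $0<\bar\Omega_1<\bar\Omega_2<\dots$ and
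\[
-(\bar\sigma^{-2}U_j')'=\bar\Omega_j^2U_j,\qquad U_j(0)=U_j(L)=0,\qquad P_j=\frac{U_j'}{\bar\Omega_j\bar\sigma^2}.
\]

\begin{defi}
A \emph{non-resonant infinite dimensional torus} is a subset of $C^\infty([0,L])^2$, homeomorphic to $\T^\N$ with the product topology, on which the evolution of $(p,u)$ is conjugate to a linear flow with rationally independent frequencies.
\end{defi}

The solutions on such a torus are almost-periodic in the sense of Bohr, and are not quasi-periodic. Our result is the following.

\begin{thm}[Main Theorem]\label{main}
Assume \eqref{eos} and fix a quiet state with $\bar s$ real analytic on $[0,L]$. Fix a finite non-empty set $S_0\subset\N$ and real numbers $a_j\ne0$, $j\in S_0$. There is a complex neighbourhood $\cU$ of $[0,L]$ such that, for every $\eta>0$ and every sufficiently small $\alpha>0$, one can find an infinite set $S\supset S_0$, a rationally independent vector $\Omega\in\R^S$, a real profile $s$ holomorphic in $\cU$, a constant $p_*$ and a continuous map $(P,U):\T^S\to C^\infty([0,L])^2$ with these properties.
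\begin{enumerate}
\item For every $\theta\in\T^S$, the functions $(p,u)=(P,U)(\theta+\Omega t,x)$ and $s(x)$ form a real analytic solution of \eqref{euler} on $\R\times[0,L]$.
\item The range of $(P,U)$ is a non-resonant infinite dimensional torus.
\item One has $\sup_\cU|s-\bar s|+|p_*-\bar p|+\max_{j\in S_0}|\Omega_j-\bar\Omega_j|\le\eta$ and, for all $\theta$ and $x$,
\[
\Big|P(\theta,x)-p_*-\alpha\sum_{j\in S_0}a_j\cos\theta_j\,P_j(x)\Big|+\Big|U(\theta,x)-\alpha\sum_{j\in S_0}a_j\sin\theta_j\,U_j(x)\Big|\le\eta\alpha .
\]
\end{enumerate}
\end{thm}

\begin{rmk}
The entropy is part of the initial datum of \eqref{euler}, so the equation contains no external parameter. The profile $s$ is, however, chosen by the proof. We obtain a dense set of analytic profiles, and we make no claim about a prescribed one. The profile $\bar s$ may be constant, although $s$ cannot be constant if the gas is genuinely nonlinear. As in \cite{BGR}, the set $S$ is sparse and the tori are not of full dimension. Reflection across the walls gives space-periodic solutions on the line, with $p,u$ of class $C^1$ and $s$ Lipschitz.
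\end{rmk}

The proof is organized as follows. In Section \ref{setting} we rewrite \eqref{euler} as an implicit function problem for the values of the solution at one wall. In Section \ref{scheme} we build the torus by adding one frequency at a time, as in \cite{Po,BGR}. This requires two results. The first, proved in Section \ref{opening}, says that a mode can be excited if its frequency moves independently of the previous ones. The second, proved in Section \ref{choice}, says that such a mode always exists. Remark \ref{strategy} describes the main ideas. The results of \cite{TY} are not used.

\section{Functional setting}\label{setting}

For $S\subseteq\N$ let $\Z^S_*$ be the set of finitely supported integer vectors indexed by $S$, and put $|\ell|=\sum_jj|\ell_j|$. Given a Banach space $Y$, we denote by $\cH_\rho(Y)$ the space of Fourier series on $\T^S$ with
\[
f(\f)=\sum_{\ell\in\Z^S_*}f_\ell\,e^{\ii\ell\cdot\f},\qquad \|f\|_\rho:=\sum_\ell|f_\ell|_Y\,e^{\rho|\ell|}<\infty .
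\]
These are the spaces of \cite{MP,CMP}. We call $\rho$ the \emph{width}. If $Y$ is a Banach algebra, so is $\cH_\rho(Y)$. We write $\avg f=f_0$, and $\Pi_N$ for the truncation to $|\ell|\le N$. For $\om\in\C^S$ we set $|\om|=\sup_j|\om_j|/j$ and $D=\om\cdot\del_\f$. Then
\[
\|Df\|_{\rho-\delta}\le|\om|\,\delta^{-1}\|f\|_\rho,\qquad \|f-\Pi_Nf\|_{\rho-\delta}\le e^{-\delta N}\|f\|_\rho .
\]
The spaces $C^n$, $L^2$, $H^n$ refer to a variable $y\in[0,\pi]$. The words even and odd refer to $\f$.

\medskip\noindent{\bf Characteristic coordinates.}
Put $H=\frac12\log(-v_p)$, so that $H_s\neq0$. Given a profile $s$, put $h(x,p)=H(p,s(x))$ and $\sigma=e^h$. We choose $\cU$ so small that $\bar s$ is holomorphic near $\overline\cU$, and $v,H$ are holomorphic near $\{\bar p\}\times\bar s(\overline\cU)$. Following Lewy \cite{Le}, we regard $t$ and $x$ as unknown functions of $(\tau,y)\in\R\times[0,\pi]$ and solve
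\begin{equation}\label{lewy}
t_\tau=\sigma x_y,\quad t_y=\sigma x_\tau,\quad u_\tau=-\sigma p_y,\quad u_y=-\sigma p_\tau,\quad dz=u\,dt+v\,dx .
\end{equation}
The first four equations give $du\wedge dx=dp\wedge dt$ and $du\wedge dt=\sigma^2dp\wedge dx$. These are the differential equations \eqref{euler} whenever $(\tau,y)\mapsto(t,x)$ is invertible. The second identity also says that $u\,dt+v\,dx$ is closed, and $z$ is the position of the gas particle.

Set $Z=(x,p)$, $\del_\pm=\del_\tau\pm\del_y$, $Z_\pm=\del_\pm Z$ and $h_\pm=\nabla h\cdot Z_\pm$. Eliminating $t$ and $u$ we get the semilinear system
\begin{equation}\label{semi}
\del_+\del_-Z=-\tfrac12\big(h_-Z_++h_+Z_-\big).
\end{equation}

We look for solutions with $t=\kappa\tau+\tilde t$, where $W=(\tilde t,x,p,u,z)$ is a function of $(\f,y)$ evaluated along a line $\f=\f_0+\om\tau$. Thus $\del_\tau$ acts on $W$ as $D$. We solve \eqref{lewy} as an evolution in $y$, starting from
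\begin{equation}\label{cauchy}
\tilde t=g(\f),\qquad p=\bar p+f(\f),\qquad x=u=z=0\qquad\text{at }y=0 .
\end{equation}
A \emph{datum} is a list $\gu=(f,g,\kappa,\om,s,\tz)$, where the number $\tz$ is the length of the tube. It is \emph{symmetric} if $f$ is even and $g$ is odd. The quiet datum $\bar\gu$ has $f=g=0$, $s=\bar s$, $\bar\kappa=\pi^{-1}\int_0^L\bar\sigma\,dx$ and $\bar\tz=\int_0^Lv(\bar p,\bar s)\,dx$. For it $x=\bar x(y)$, with $\bar\sigma\bar x'=\bar\kappa$. We measure the frequency separately, and set
\[
\|\gu\|_\rho=\sum_\ell(1+|\ell|)(|f_\ell|+|g_\ell|)e^{\rho|\ell|}+|\kappa|+\sup_\cU|s|+|\tz| .
\]
The next two lemmata are proved in Appendix \ref{app}. The constant $B\geq2$ is fixed below.

\begin{lemma}[Evolution from the wall]\label{side}
There is $r_*>0$, independent of $S$, with the following property. Let $\frac12\le\rho\le2$ and $0<\delta<\frac1{50}$. If
\[
\|\gu-\bar\gu\|_\rho<2r_*,\qquad|\om|<2B,\qquad|\mathrm{Im}\,\om|<3\delta,
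\]
then \eqref{lewy}, \eqref{cauchy} has a unique solution $W(\gu)$ near the quiet one. It is a holomorphic function of $\gu$ with values in $\cH_{\rho-11\delta}(C^n)$, bounded by $C_n\delta^{-n}$. In $\cH_{\rho-11\delta}(C^0)$, the functions $W$, $DW$, $\del_yW$ differ from their quiet values by at most $C\|\gu-\bar\gu\|_\rho$. If $\gu$ is symmetric, then $x,p,z$ are even and $\tilde t,u$ are odd. If $\gu$ is real, so is $W$.
\end{lemma}

The equation to be solved is
\begin{equation}\label{F}
\cF(\gu):=(x-L,\;z-\tz)\big|_{y=\pi}=0 .
\end{equation}
It implies the boundary condition for $u$, because \eqref{lewy} gives
\begin{equation}\label{uwall}
u=(Dz-vDx)/(\kappa+D\tilde t) .
\end{equation}
We take $r_*$ so small that $\sigma$, $x_y$ and $\kappa+D\tilde t$ have bounded inverses in our algebras, and that
\begin{equation}\label{sector}
\|x(\cdot,y)-\bar x(y)\|_{\rho-11\delta}\le\tfrac12\bar x(y).
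\end{equation}
For a real solution of \eqref{F}, the map $(\tau,y)\mapsto(t,x)$ is then a diffeomorphism onto $\R\times[0,L]$, since its differential is uniformly close to the quiet one.

\medskip\noindent{\bf The linearized equation.}
Using \eqref{semi} we define
\begin{equation}\label{V}
V:=-\sigma^{1/2}\del_+\del_-\sigma^{-1/2}=\tfrac12\nabla^2h(Z_+,Z_-)-\tfrac34h_+h_-,\qquad \cL:=D^2-\del_y^2+V,
\end{equation}
and
\[
m:=\frac1{2\pi}\int_0^\pi\avg V\,dy .
\]
A hat denotes the derivative of a quantity along a variation $\hu$ of the datum. For a variation with $\hat s=0$ we introduce the good unknown of Alinhac \cite{Al},
\[
w[\hu]:=\sigma^{-1/2}\big(\hat z-u\,\hat{\tilde t}-v\,\hat x\big).
\]
We write $\psi_j$ for the good unknown of the translation $(\hat f,\hat g)=\del_{\f_j}(f,g)$, and $\psi=(\psi_j)_{j\in S}$.

\begin{lemma}\label{good}
$(i)$ If $\hat\kappa=0$, then $w=w[\hu]$ solves $\cL w+2\hat\om\cdot D\psi=0$. At $y=0$ one has
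\begin{equation}\label{wdata}
w=0,\qquad w_y=-\sigma^{3/2}x_y\Big(\hat f-\frac{\hat g\,Df}{\kappa+Dg}\Big).
\end{equation}
$(ii)$ Given an odd function $\zeta$ and $c\in\C$, put $\zeta^\pm=\frac12\big(\zeta(\f+\om y)\pm\zeta(\f-\om y)\big)$. The variation
\[
\hat f=\zeta Df,\qquad\hat g=\zeta(\kappa+Dg),\qquad\hat\kappa=c\kappa,\qquad\hat\om=c\om
\]
has $w[\hu]=0$ and $\hat x=\zeta^+Dx+(\zeta^-+cy)x_y$.

\noindent$(iii)$ If $\cL w=F$ and $w=w_y=0$ at $y=0$, then the norm of $w$ in $\cH_{\rho-22\delta}(H^2)$ is at most $C\delta^{-2}$ times the norm of $F$ in $\cH_{\rho-11\delta}(L^2)$.
\end{lemma}

For the quiet datum we write $\bar V$ and $\bar m$. With $h$ regarded as a function of $y$, one has $2\pi\bar m=-\frac12[h_y]_0^\pi+\frac14\int_0^\pi h_y^2\,dy$. Adding to $\bar s$ a multiple of $k^{-1}e^{-kx}$ moves $h_y(0)$ at a rate bounded away from zero, and the other terms at a rate $O(1/k)$. Hence an arbitrarily small change of $\bar s$ makes $\bar m\ne0$. Such a change is absorbed by $\eta$ in Theorem \ref{main}. So we assume $\bar m\neq0$, and we take $r_*$ so small that $m\ne0$ for all the data under consideration.

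\medskip\noindent{\bf Linear operators.}
The Dirichlet operator $-\del_y^2+\bar V$ is positive, because $\bar\sigma^{-1/2}$ is a positive solution of the homogeneous equation on $[0,\pi]$. Let $\Lambda$ be its square root, with eigenvalues $\lambda_n$ and normalized eigenfunctions $\chi_n$. We recall from \cite[Chapter 2]{PT} that the eigenvalues are simple, that the functions $\chi_n^2$ are linearly independent, and that
\[
\lambda_n=n+O(n^{-1}),\qquad \chi_n=\sqrt{2/\pi}\,\sin ny+O(n^{-1}),\qquad\chi_n'=\sqrt{2/\pi}\,n\cos ny+O(1).
\]
We fix $B\ge2$ with $B>\sup_n\lambda_n/n$.

In terms of $X=(\Lambda w,Dw)\in L^2\times L^2$, the Dirichlet problem for $\cL w=0$ reads $DX=\cA X$, where
\[
\cA(X^1,X^2)=\big(\Lambda X^2,\,-\Lambda X^1-(V-\bar V)\Lambda^{-1}X^1\big).
\]
In the basis $\be_{\pm n}=(\chi_n,\pm\ii\chi_n)/\sqrt2$ we have $\cA=\ii\lambda+K$, with $\lambda=\mathrm{diag}(\lambda_n)$ and $\lambda_{-n}=-\lambda_n$. Let $\cK$ be the Banach algebra of operators with $\|R\|_\cK:=\|R\Lambda^{1/4}\|_{HS}<\infty$, where $HS$ is the Hilbert-Schmidt norm. It is a left ideal among the bounded operators. Since $\sum n^{-3/2}<\infty$, we have $\|K\|_\cK\le C\sup_y|V-\bar V|$. The involution $J(X^1,X^2)=(X^1,-X^2)$ exchanges $\be_n$ and $\be_{-n}$. For a symmetric datum $\cA(-\f)=-J\cA(\f)J$.

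Let now $S$ be finite. Let $E$ be the span of the $\be_n$ with $n\in\pm S$, and let $E^\pm$ be the eigenspaces of $J$ in $E$. We denote by $\Pi$ the average in $\f$ followed by the projection on $E$.

A \emph{normal form} is a constant operator $\cN$, with $\cN-\ii\lambda\in\cK$, such that
\[
\cN\be_n=\ii\mu_n\be_n,\quad\mu_{-n}=-\mu_n\quad(n\notin\pm S),\qquad \cN|_E=\cT,\quad \cT E^+\subseteq E^-,\quad\cT E^-=0 .
\]
In particular $\cT^2=0$.A \emph{frame} is an operator $\Phi(\f)$ with $\Phi^{\pm1}-1\in\cH_\rho(\cK)$ and $\Phi(-\f)=J\Phi(\f)J$, such that the commutators $[\lambda,\Phi^{\pm1}]$ are bounded. Hence $\Phi^{\pm1}$ preserve the domain of $\Lambda$. The \emph{remainder} $R$ is defined by
\begin{equation}\label{conj}
(D-\cA)\Phi=\Phi(D-\cN-R),
\end{equation}
and it satisfies $R(-\f)=-JR(\f)J$. We also set
\[
\psi_j^0=\psi_j-\frac y\pi\,\psi_j(\cdot,\pi),\qquad X_j=(\Lambda\psi^0_j,D\psi_j^0),\qquad G_j=\Pi\Phi^{-1}X_j\qquad(j\in S).
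\]
Since $\psi_j$ is odd, $G_j\in E^-$. We call $G:\C^S\to E^-$ the matrix with columns $G_j$.

Finally we put $\mu_j=\om_j$ for $j\in S$, and $\mu_0=0$. For a finite set $S'\supseteq S$, the \emph{divisors of $S'$} are the numbers
\begin{equation}\label{div}
\Delta=\sum_{j\in S'}\ell_j\mu_j+\mu_n-\mu_{n'},\qquad\ell\in\Z^{S'},\quad n,n'\in\Z\setminus\pm S',\quad(\ell,n-n')\ne(0,0).
\end{equation}
Note that $\mu_n-n=O(|n|^{-1/4})$. Letting $n,n'\to\infty$, we see that a lower bound for the divisors of $S$ with a given $\ell\ne0$ also holds for $\mathrm{dist}(\om\cdot\ell,\Z)$, and hence for $|\sin(\pi\om\cdot\ell)|$.

\begin{defi}\label{regular}
A \emph{regular torus} of width $\rho\in(1,2]$ on a finite set $S$ consists of a real symmetric datum with $\|\gu-\bar\gu\|_\rho<r_*$ and $|\om|<B$, a real frame and a real normal form, such that:
\begin{enumerate}
\item $\cF(\gu)=0$, $R=0$ and $G$ is invertible;
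\item for every $\eta>0$ one has $\inf|\Delta|e^{\eta|\ell|}>0$, the infimum being over the divisors of $S$;
\item the map $\gt\mapsto\hat\om[\gt]$ sends the tangent vectors onto $\R^S$.
\end{enumerate}
A \emph{tangent vector} is a real symmetric variation $\gt$ of all the components of $\gu$, with finite norm in every width smaller than $\rho$, such that $d\cF(\gu)\gt=0$.
\end{defi}

To a tangent vector we associate
\begin{equation}\label{muhat}
\hat R=\Phi^{-1}\big(\hat K\Phi-\hat\om\cdot\del_\f\Phi\big),\qquad\hat\mu_n=-\ii\avg{\hat R_{nn}}\quad(n\notin\pm S),\qquad\hat\mu_j=\hat\om_j\quad(j\in S),
\end{equation}
and $\hat\mu_0=0$. The $\hat\mu_n$ are real linear functionals of $\gt$, and $\hat\mu_n[\gt]=O(|n|^{-1/4})$ for each $\gt$. We define $\hat\Delta$ by replacing $\mu$ with $\hat\mu$ in \eqref{div}.

\begin{defi}
A finite set $S'\supset S$ is \emph{non-degenerate} for a regular torus if the functionals $\hat\mu_j$, $j\in S'$, are linearly independent, and every divisor of $S'$ satisfies $\Delta\ne0$ or $\hat\Delta\ne0$.
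\end{defi}

\section{The iterative scheme}\label{scheme}

\begin{prop}\label{iter}
For every sufficiently small $\alpha>0$ there is a sequence of regular tori $\gu_k$, $k\ge0$, on sets $S_0\subset S_1\subset\dots$, with frequencies $\om^{(k)}$, such that the following hold.
\begin{enumerate}
\item As $\alpha\to0$ one has $\|\gu_0-\bar\gu\|_1\to0$ and $\om^{(0)}_j\to\lambda_j$. Moreover, for suitable constants $p_*\to\bar p$, the solution $W(\gu_0)$ satisfies
\begin{equation}\label{lead}
\alpha^{-1}(p-p_*,u)\to\sum_{j\in S_0}a_j\big(\cos\f_j\,P_j(\bar x(y)),\,\sin\f_j\,U_j(\bar x(y))\big)
\end{equation}
uniformly for real $\f$ and $y$.
\item The set $S_{k+1}\setminus S_k$ has exactly one element, and
\[
\|\gu_{k+1}-\gu_k\|_1+\max_{j\in S_k}|\om_j^{(k+1)}-\om_j^{(k)}|\le\varepsilon_k ,
\]
where $\varepsilon_k>0$ can be chosen freely once $\gu_0,\dots,\gu_k$ are known.
\end{enumerate}
\end{prop}

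We deduce Proposition \ref{iter} from the next two statements.

\begin{prop}\label{open}
Let $\gu$ be a regular torus of width $\rho$ on $S$, and let $1<\rho'<\rho$. Let $S'\supsetneq S$ be non-degenerate, with $|\mu_j|<Bj$ for $j\in S'$. For every sufficiently small $\alpha>0$ there is a regular torus $\gu'$ of width $\rho'$ on $S'$ such that, as $\alpha\to0$,
\[
\|\gu'-\gu\|_{\rho'}\to0,\qquad\om'_j\to\mu_j\quad(j\in S').
\]
If $S=\emptyset$, $\gu=\bar\gu$, $\Phi=1$ and $S'=S_0$, one can also arrange \eqref{lead}.
\end{prop}

\begin{prop}\label{pick}
For every regular torus on $S$ there are arbitrarily large $j_*\in\N$ such that $S\cup\{j_*\}$ is non-degenerate.
\end{prop}

\begin{rmk}\label{strategy}
In our setting the change of variables of \cite{CMP} is the map $(\tau,y)\mapsto(t,x)$. It acts on the whole nonlinear equation, and it is corrected at every Newton step by means of Lemma \ref{good}$(ii)$. The linearized operator therefore always has the form $D^2-\del_y^2+V$. As in \cite{CMP}, the frame $\Phi$ serves only to invert this operator. It is never recomputed from the beginning, since the potentials of two consecutive steps differ by a very small function of slightly smaller width.

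The main new point is Proposition \ref{pick}. One would like to move the frequency $\mu_j$ with the $j$-th harmonic of the entropy. But a wave of amplitude $\alpha$ displaces the characteristics by $O(\alpha)$, and this washes out the effect of that harmonic when $j\gg1/\alpha$. We use instead an entropy layer at the wall. A thin layer hardly affects any fixed mode, but it moves the coefficient $m$ in the expansion $\mu_n=n+m/n+\dots$, so some high mode must respond. We excite the mode whose response is largest. This choice rules out all resonances of order three or more in the new mode, and the remaining ones can be treated by hand.
\end{rmk}

\subsection{The zero-th step}

The quiet datum, with $S=\emptyset$, $\Phi=1$ and $\cN=\ii\lambda$, is a regular torus of width $2$. We claim that every finite set is non-degenerate for it. It is enough to show that all the functionals $\hat\mu_n$, $n\in\N$, are linearly independent. By \eqref{muhat},
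\[
\hat\mu_n=\frac1{2\lambda_n}\int_0^\pi\hat V\chi_n^2\,dy .
\]
The $\chi_n^2$ are independent, so it suffices to check that the attainable $\hat V$ are dense in $C^0$.

Consider the quiet states with pressure $\bar p$ and variable profile. For them $V=\vartheta_{yy}/\vartheta$, where $\vartheta=\sigma^{-1/2}$ is regarded as a function of $y$. Given a smooth $\hat V$, solve $\hat\vartheta_{yy}-\bar V\hat\vartheta=\vartheta\hat V$ and put $\hat h=-2\hat\vartheta/\vartheta$. Put $\hat x(y)=\int_0^y(\hat\kappa-\bar\kappa\hat h)/\bar\sigma$, with $\hat\kappa$ chosen so that $\hat x(\pi)=0$. The variation of the profile given by $\hat s(\bar x(y))=\hat h/H_s-\bar s'\hat x$ then produces $\hat V$. The map $\hat s\mapsto\hat V$ is continuous from $C^2$ to $C^0$, and $\hat s$ can be approximated by polynomials. This proves the claim.

Proposition \ref{open} with $S'=S_0$ now gives $\gu_0$ and item 1 of Proposition \ref{iter}.

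\subsection{The $k+1$-th step}

Given $\gu_k$, Proposition \ref{pick} provides $j_*$, which we take so large that $|\mu_{j_*}|<2j_*$. We apply Proposition \ref{open} to $S_{k+1}=S_k\cup\{j_*\}$, with any smaller width larger than $1$ and with a sufficiently small amplitude. This gives item 2 and proves Proposition \ref{iter}.

\subsection{Convergence of the scheme}

We now prove Theorem \ref{main}. On a regular torus $\psi_j\ne0$ for $j\in S$, because $G$ is invertible. By Lemma \ref{good}$(i)$ and $(iii)$, the function
\[
d_j:=\del_{\f_j}f-\frac{\del_{\f_j}g\;Df}{\kappa+Dg}
\]
is then not identically zero. Also $\om\cdot\ell\ne0$ for $\ell\neq0$.

We choose the $\varepsilon_k$ summable and so small that, for every $k$, the steps after the $k$-th change each of the numbers
\[
\sup_\f|d_j|\quad(j\in S_k),\qquad|\om\cdot\ell|\quad(\ell\in\Z^{S_k},\ 0<|\ell|\le k)
\]
by less than half its value. These are finitely many conditions at each step. We also require $\sum_k\varepsilon_k\le\alpha^2$.

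The data converge in width $1$ to a datum $\gu$ on $S=\bigcup_kS_k$, with $|\om|\le B$. By Lemma \ref{side}, $\cF(\gu)=0$ and \eqref{lead} still holds. The vector $\om$ is rationally independent, and no $d_j$ vanishes identically.

Put $\Omega=\om/\kappa$ and consider
\[
\Theta:\T^S\times[0,\pi]\to\T^S\times[0,L],\qquad\Theta(\f,y)=\big(\f+\Omega\,\tilde t(\f,y),\,x(\f,y)\big).
\]
This map preserves every orbit of the linear flow, and over such an orbit it is the diffeomorphism $(\tau,y)\mapsto(t,x)$. Hence it is a continuous bijection between compact spaces, and so a homeomorphism. We define $(P,U)=(p,u)\circ\Theta^{-1}$. By the chain rule all the $x$-derivatives of $(P,U)$ are continuous, and $(P,U)(\theta+\Omega t,x)$ solves \eqref{euler}.

Since $|\om\cdot\ell|\le B|\ell|$, the solution is analytic in $\tau$ for each $y$. It is then analytic in $(\tau,y)$, by the Cauchy-Kovalevskaya theorem and uniqueness for the hyperbolic system \eqref{semi}. This proves item 1. Item 3 follows from item 1 of Proposition \ref{iter}, because $\bar\Omega_j=\lambda_j/\bar\kappa$ and because $\tilde t\to0$, $x\to\bar x(y)$ as $\alpha\to0$.

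It remains to prove item 2. Differentiating $P(\f+\Omega g(\f),0)=\bar p+f(\f)$ we find
\[
(\del_{\theta_j}P)(\f+\Omega g(\f),0)=d_j(\f).
\]
So $P$ depends on every angle. Let $\mathcal G\subseteq\Z^S_*$ be the group generated by the Fourier support of $(P,U)$. It is free, being a subgroup of a free abelian group, and it is not finitely generated. Let $\ell^{(1)},\ell^{(2)},\dots$ be a basis. Then $(P,U)$ factors through the surjection $\theta\mapsto(\ell^{(k)}\cdot\theta)_k\in\T^\N$, and the numbers $\ell^{(k)}\cdot\Omega$ are rationally independent.

The factor map is injective. Indeed, suppose that $(P,U)(\theta,\cdot)=(P,U)(\theta',\cdot)$. The two corresponding solutions have the same Taylor series at $t=0$, so they coincide. The orbits of the linear flow are dense, hence $(P,U)$ is invariant under translation by $\theta-\theta'$. This means that $\ell\cdot(\theta-\theta')\in2\pi\Z$ for all $\ell\in\mathcal G$. \qed

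\section{Proof of Proposition \ref{open}}\label{opening}

We begin with one step of a Newton scheme. The modes just excited have a small amplitude $\alpha$, and we have to keep track of it. Let $S=S^\flat\cup S^\sharp$ be a partition of a finite set and let $\alpha\in(0,1]$, with $\alpha=1$ if $S^\sharp$ is empty. Put $\alpha_j=1$ on $S^\flat$ and $\alpha_j=\alpha$ on $S^\sharp$. Let $\gu^\flat$ be the datum obtained by averaging $f$ and $g$ over the angles in $S^\sharp$. For a variation with $\hat s=0$ and $\hat\tz=0$ we set
\[
|\hu|=\|\hu\|+\sum_{j\in S}\alpha_j|\hat\om_j| .
\]

An \emph{approximate torus} of width $\rho\in[1,2]$, size $M\ge1$ and error $\epsilon$ consists of a symmetric datum with $\|\gu-\bar\gu\|_\rho<r_*$ and $|\om|<B$, a frame and a normal form, all possibly complex, such that
\begin{gather*}
\|\cF(\gu)\|_\rho\le\alpha\epsilon,\qquad\|R\|_\rho\le\epsilon,\\
\|\Phi^{\pm1}-1\|_\rho,\quad\|\cN-\ii\lambda\|_\cK,\quad\|\mathrm{diag}(\alpha_j)G^{-1}\|,\quad\alpha^{-1}\|\gu-\gu^\flat\|_\rho\ \le\ M .
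\end{gather*}
In the application all the data tend to the given regular torus, so the two strict inequalities persist. We shall not check them again.

Given small $\gamma,\delta>0$ and $N\ge1$, we assume that
\begin{equation}\label{hyp}
|\mathrm{Im}\,\om|\le\delta,\qquad e^{-\delta N}\le\epsilon,\qquad\Gamma\epsilon\le1,\qquad|\Delta|\ge\gamma\ \text{ for the divisors of $S$ with }|\ell|\le N .
\end{equation}
Here $\Gamma=C(MN/\gamma\delta)^{C_0}$, where $C_0$ is a large absolute constant and $C$ depends on the quiet state and on $S$. We write $a\prec b$, or $a=\cO(b)$, for a bound by $b$ times a factor of this form. Each such bound holds after reducing the width by a fixed multiple of $\delta$, which we omit from the notation. Finitely many bounds are used. We let $\Gamma$ dominate all the resulting factors, and we call $c_0\delta$ the total loss of width.

All the constructions below are given by explicit formulae. They preserve reality and holomorphic dependence on parameters.

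\subsection{Variations of the datum}

\begin{lemma}\label{taylor}
One has $\psi_j=\cO(\alpha_j)$ in $\cH(C^2)$. At $y=\pi$, both $u$ and $\psi_j$ are $\cO(\|\cF\|)$. If $|\hu|\le c\,\delta\alpha$, with $c$ a small constant, then in $\cH(C^2)$
\[
W(\gu+\hu)-W(\gu)=\cO(|\hu|),\qquad W(\gu+\hu)-W(\gu)-dW(\gu)\hu=\cO(|\hu|^2/\alpha).
\]
The same estimates hold for $V$ in $\cH(C^0)$.
\end{lemma}

\begin{proof}
By Lemma \ref{side} and the Cauchy estimates, $W$ is Lipschitz in the datum and in the frequency, with constant $\cO(1)$. The function $W(\gu^\flat)$ depends neither on $\f_j$ nor on $\om_j$ for $j\in S^\sharp$, and $W(\gu)-W(\gu^\flat)=\cO(\alpha)$. This gives the bound on $\psi_j$.

It also shows that $W(\gu+\hu)-W(\gu)=\cO(\alpha)$ on the whole ball $|\hu|\le2c\,\delta\alpha$, although there the frequencies in $S^\sharp$ move by as much as $2c\,\delta$. The Cauchy estimates on this ball give the two displayed bounds. The argument for $V$ is the same. The values at $y=\pi$ are estimated by means of \eqref{uwall} and the definition of $\psi_j$.
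\end{proof}

The next lemma recovers a variation of the datum, including the change of coordinates, from its good unknown.

\begin{lemma}\label{recon}
Let $w\in\cH(H^2)$ be even with $w(\cdot,0)=0$, let $Y_1$ be an even function, and let $\hat\om\in\C^S$. Put
\[
a=\|w\|_{H^2}+\|Y_1\|+\sum_j\alpha_j|\hat\om_j|,\qquad\varrho=\|\cL w+2\hat\om\cdot D\psi\|_{L^2}.
\]
There is a symmetric variation $\hu$, linear in $(w,Y_1,\hat\om)$, such that $|\hu|\prec a$, $\|w[\hu]-w\|_{H^2}\prec\varrho$ and
\[
d\cF(\gu)\hu=\big(Y_1,\ \sigma^{1/2}w+vY_1\big)\big|_{y=\pi}+\cO(\varrho+\epsilon a).
\]
\end{lemma}

\begin{proof}
Let $\hu_1$ have the components $\hat f=-w_y/(\sigma^{3/2}x_y)|_{y=0}$ and $\hat\om$, the others being zero. By Lemma \ref{good}$(i)$ and $(iii)$, $w[\hu_1]-w=\cO(\varrho)$.

Let $\hat x_1=\cO(a)$ be the corresponding variation of $x$. Consider the even function $Q=(Y_1-\hat x_1)/x_y$ at $y=\pi$. Let $\hu_2$ be the variation of Lemma \ref{good}$(ii)$ with
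\[
c=\avg Q/\pi,\qquad\zeta=\sum_{0<|\ell|\le N}\frac{Q_\ell\,e^{\ii\ell\cdot\f}}{\ii\sin(\pi\om\cdot\ell)} .
\]
At $y=\pi$ we have $\zeta^-+c\pi=\Pi_NQ$ and $Dx=\cO(\epsilon)$. Hence $\hu=\hu_1+\hu_2$ satisfies $\hat x=Y_1+\cO(\epsilon a)$ there, while $w[\hu]=w[\hu_1]$. Finally $\hat z=\sigma^{1/2}w[\hu]+u\,\hat{\tilde t}+v\hat x$, and $u=\cO(\epsilon)$ at $y=\pi$.
\end{proof}

This proof uses neither the frame nor the normal form. The only divisors in it are the $\sin(\pi\om\cdot\ell)$.

\subsection{The approximate inverse}

\begin{lemma}\label{inverse}
For every pair $Y=(Y_1,Y_2)$ of even functions there is a symmetric variation $\hu$, linear in $Y$, with $\hat s=0$, $\hat\tz=0$ and
\[
|\hu|\prec\|Y\|,\qquad\|d\cF(\gu)\hu-Y\|\prec\epsilon\|Y\| .
\]
\end{lemma}

\begin{proof}
The operator $D-\cN$ commutes with $\Pi$. By \eqref{hyp} and $\cT^2=0$, it has an inverse of size $\cO(1)$ on the range of $\Pi_N(1-\Pi)$.

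Since $\cL\psi_j=0$, Lemma \ref{taylor} gives
\begin{equation}\label{kernel}
(D-\cA)X_j=(0,\cL\psi_j^0)=\cO(\|\cF\|),\qquad X_j=\cO(\alpha_j).
\end{equation}
Therefore $(D-\cN)\Phi^{-1}X_j=\cO(\alpha_j\epsilon)$, and so
\begin{equation}\label{kernel2}
\Phi^{-1}X_j=G_j+\cO(\alpha_j\epsilon).
\end{equation}

Put $b=\sigma^{-1/2}(Y_2-vY_1)|_{y=\pi}$, $F=-\cL(yb/\pi)$ and $\Xi=\Phi^{-1}(0,F)$. Since $F$ is even, $\Xi(-\f)=-J\Xi(\f)$, and hence $\Pi\Xi\in E^-$. We may thus define
\[
\hat\om=G^{-1}\Pi\Xi,\qquad X=\Phi(D-\cN)^{-1}\Pi_N(1-\Pi)\Xi .
\]
Then $\alpha_j\hat\om_j$ and $X$ are $\cO(\|Y\|)$, and $X(-\f)=JX(\f)$. By \eqref{conj} and \eqref{kernel2},
\[
(D-\cA)X+\sum_j\hat\om_jX_j=(0,F)+(\varrho^1,\varrho^2),\qquad\varrho^1,\varrho^2=\cO(\epsilon\|Y\|)\ \text{ in }\cH(L^2).
\]
Eliminating $X^2$, we see that the even function $w^0=\Lambda^{-1}X^1$, which vanishes at both ends, solves
\begin{equation}\label{scalar}
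\cL w^0+2\hat\om\cdot D\psi^0=F+\varrho^2+\Lambda^{-1}D\varrho^1 .
\end{equation}
Moreover $\hat\om\cdot(\psi-\psi^0)=\cO(\epsilon\|Y\|)$. Hence $w=w^0+yb/\pi$ satisfies $\cL w+2\hat\om\cdot D\psi=\cO(\epsilon\|Y\|)$. This equation also bounds $w_{yy}$, so $\|w\|_{H^2}\prec\|Y\|$. As $w(\cdot,\pi)=b$, Lemma \ref{recon} concludes the proof.
\end{proof}

\begin{rmk}\label{exact}
On a regular torus the proofs of Lemmata \ref{recon} and \ref{inverse} apply with $\epsilon=0$ and without truncation. By item 2 of Definition \ref{regular}, each division costs an arbitrarily small loss of width. Thus $d\cF(\gu)$ has an exact right inverse, which is bounded after an arbitrarily small loss of width.
\end{rmk}

\subsection{Reducibility}

\begin{lemma}[The KAM step]\label{step}
Under \eqref{hyp} there is an approximate torus $(\gu_+,\Phi_+,\cN_+)$ of width $\rho-c_0\delta$, size $M+\Gamma\epsilon$ and error $\Gamma\epsilon^2$, with the same $s$ and $\tz$, such that
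\begin{gather*}
|\gu_+-\gu|+\|W(\gu_+)-W(\gu)\|\le\Gamma\|\cF(\gu)\|,\qquad\|\Phi_+^{\pm1}-\Phi^{\pm1}\|+\|\cN_+-\cN\|_\cK\le\Gamma\epsilon,\\
|\mu_n^+-\mu_n+\ii\avg{R_{nn}}|\le\Gamma\|\cF(\gu)\|/\alpha\qquad(n\notin\pm S).
\end{gather*}
\end{lemma}

\begin{proof}
{\sc Correction of the datum.} Apply Lemma \ref{inverse} to $Y=-\cF(\gu)$ and set $\gu_+=\gu+\hu$. By Lemma \ref{taylor}, $\cF(\gu_+)=\cO(\alpha\epsilon^2)$. With the new datum and the old $\Phi$ and $\cN$, the remainder in \eqref{conj} is
\[
\tilde R=R+\Phi^{-1}\big((K_+-K)\Phi-(\om_+-\om)\cdot\del_\f\Phi\big)=R+\cO(\|\cF(\gu)\|/\alpha)=\cO(\epsilon).
\]
From now on $D=\om_+\cdot\del_\f$. The divisors with $|\ell|\le N$ are still at least $\gamma/2$.

{\sc Correction of the frame.} Let $\mathcal Z$ be the part of $\avg{\tilde R}$ formed by the diagonal entries and by the block acting in $E$. We solve
\[
D\Psi-[\cN,\Psi]=\Pi_N\tilde R-\mathcal Z .
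\]
Extend $\cT$ by zero outside $E$. The operator $\Psi\mapsto D\Psi-[\cN-\cT,\Psi]$ multiplies each entry that occurs on the right by $\ii$ times a divisor, the indices in $\pm S$ playing the role of the index $0$. It commutes with $\Psi\mapsto[\cT,\Psi]$, whose cube is zero. The norm of $\cK$ is a weighted $\ell^2$ norm of the entries, so there is a solution $\Psi=\cO(\epsilon)$. It satisfies $\Psi(-\f)=J\Psi(\f)J$.

The equation shows that $[\lambda,\Psi]$ is bounded, and by the Neumann series so is $[\lambda,(1+\Psi)^{-1}]$. Thus $\Phi_+=\Phi(1+\Psi)$ is a frame. It conjugates $D-\cA_+$ to $D-\cN-\mathcal Z-R'$, where
\[
R'=(1+\Psi)^{-1}\big((1-\Pi_N)\tilde R+\tilde R\Psi-\Psi\mathcal Z\big)=\cO(\epsilon^2).
\]
By Lemma \ref{taylor}, the columns of the new matrix $G^+$ satisfy $G_j^+-G_j=\cO(\alpha_j\epsilon)$. This preserves the bound on $\mathrm{diag}(\alpha_j)G^{-1}$, up to $\cO(\epsilon)$.

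{\sc The new normal form.} The operator $\mathcal Z$ anticommutes with $J$. So its diagonal entries outside $E$ are odd in $n$, and it maps $E^\pm$ into $E^\mp$. The only part of $\mathcal Z$ not allowed in a normal form is its restriction $\mathcal Z^-$ to $E^-$.

We estimate $\mathcal Z^-$ by using the derivatives of the approximate torus as approximate solutions, in the spirit of \cite{BB}. By \eqref{kernel} for the new datum,
\[
(D-\cN-\mathcal Z)\Phi_+^{-1}X_j^+=\cO(\alpha_j\epsilon^2).
\]
Applying $\Pi$ and using $\cT G_j^+=0$, we obtain $\mathcal Z^-G_j^+=\cO(\alpha_j\epsilon^2)$. Hence $\mathcal Z^-=\cO(\epsilon^2)$. We set $\cN_+=\cN+\mathcal Z-\mathcal Z^-$ and $R_+=R'+\mathcal Z^-$, and all the stated bounds follow.
\end{proof}

\subsection{Excitation of the new modes}

Fix real numbers $b_j\neq0$ for $j\in S'\setminus S$. The constant $C$ in $\Gamma$ may now depend on them and on $S'$.

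\begin{lemma}\label{excite}
Consider an approximate torus on $S$, with $S^\sharp=\emptyset$, whose error is $\alpha^2$. Put $\om_j=\mu_j$ for $j\in S'\setminus S$, and suppose that $|\om|<B$. Assume that $\Gamma\alpha\le1$, and that \eqref{hyp} holds for $\epsilon=\alpha^2$ and for the divisors of $S'$. Put
\[
X=\sum_{j\in S'\setminus S}b_j\big(e^{\ii\f_j}\Phi\be_j+e^{-\ii\f_j}\Phi\be_{-j}\big),\qquad w=\Lambda^{-1}X^1 .
\]
There is a variation $\hu=\cO(1)$ of $(f,g)$, with $\|w[\hu]-w\|_{H^2}\prec\alpha^2$, such that $\gu+\alpha\hu$ is the datum of an approximate torus on $S'$. The new torus has $S^\sharp=S'\setminus S$, amplitude $\alpha$, width $\rho-c_0\delta$, size $\Gamma$ and error $\Gamma\alpha$. The numbers $\mu_n$ are unchanged.
\end{lemma}

\begin{proof}
By \eqref{conj}, $(D-\cA)X=\cO(\alpha^2)$. As in \eqref{scalar}, it follows that $X^2=Dw+\cO(\alpha^2)$, $\cL w=\cO(\alpha^2)$ and $\|w\|_{H^2}\prec1$.

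Apply Lemma \ref{recon} on $\T^{S'}$, with all the weights $\alpha_j$ equal to $1$, $Y_1=0$ and $\hat\om=0$. The coefficients do not depend on the new angles, so $\hu$ contains only the harmonics $e^{\pm\ii\f_j}$ of those angles. In particular its components $\hat\kappa$ and $\hat\om$ vanish. We have $d\cF(\gu)\hu=\cO(\alpha^2)$, and hence $\cF(\gu+\alpha\hu)=\cO(\alpha^2)$.

Let $\mathcal E(\f)$ multiply $\be_{\pm j}$ by $e^{\pm\ii\f_j}$ for $j\in S'\setminus S$, and fix the other basis vectors. We take $\Phi\mathcal E$ as the new frame. The new normal form is obtained from $\cN$ by replacing the entries $\pm\ii\mu_j$, $j\in S'\setminus S$, with zero. The new remainder is $\cO(\alpha)$, because $V$ has changed by $\cO(\alpha)$.

For $j\in S$, the new column $G_j$ is the old one up to $\cO(\alpha)$. For $j\in S'\setminus S$ we have $\psi_j=\alpha\del_{\f_j}w+\cO(\alpha^2)$, hence $X_j=\alpha\del_{\f_j}X+\cO(\alpha^2)$ and
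\[
\alpha^{-1}G_j=\ii b_j(\be_j-\be_{-j})+\cO(\alpha).
\]
This gives the bound on $\mathrm{diag}(\alpha_j)G^{-1}$.
\end{proof}

\subsection{Choice of the parameters}

We return to the regular torus and to the non-degenerate set $S'$ of Proposition \ref{open}. We denote by $\mathbb D(\xi,r)\subset\C^d$ the polydisc with centre $\xi$ and radius $r$.

\begin{lemma}\label{select}
There are tangent vectors $\gt_1,\dots,\gt_d$, the first $|S'|$ of which are dual to $(\hat\mu_j)_{j\in S'}$, and a number $\eta_0>0$ with the following property. Let $\xi_0\in\R^d$, and let $\mu_n(\xi)$, $n\in\N$, be holomorphic on $\mathbb D(\xi_0,r/2)$ and real for real $\xi$. Assume that
\begin{equation}\label{close}
|\mu_n(\xi)-\mu_n|+|\del_{\xi_\nu}\mu_n(\xi)-\hat\mu_n[\gt_\nu]|\le\eta_0,\qquad|\mu_n(\xi)-n|\le C'n^{-1/4}.
\end{equation}
If $r$ is small enough, depending on $C'$, there is a real $\xi'\in\mathbb D(\xi_0,r/4)$ such that all the divisors of $S'$ with $|\ell|\le\log^3(r^{-11})$ satisfy $|\Delta(\xi)|\ge2r^{11}$ on $\mathbb D(\xi',r^{11})$.
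\end{lemma}

\begin{proof}
We first choose the $\gt_\nu$ so that, for some $c>0$ and all the divisors of $S'$,
\begin{equation}\label{trans}
|\Delta|+\max_\nu|\hat\Delta[\gt_\nu]|\ge c(1+|\ell|).
\end{equation}
Start with the dual vectors. For large $|\ell|$, \eqref{trans} holds because the $\hat\mu_n[\gt_\nu]$ are bounded. Let then $\ell$ be bounded. If $|n-n'|$ is large, $|\Delta|\ge1$. If $|n|$ and $|n'|$ are both large, then $\max_\nu|\hat\Delta[\gt_\nu]|\ge\frac12$ for $\ell\ne0$, and $|\Delta|\ge\frac12$ for $\ell=0$. Finitely many divisors remain. For each of them with $\Delta=0$ we add a tangent vector on which $\hat\Delta\ne0$.

Let $\eta_0$ be small. By \eqref{close} and \eqref{trans}, for each divisor either $|\Delta(\xi)|\ge c/4$ on the polydisc, or some partial derivative of $\Delta(\xi)$ has modulus at least $c/4$ there. So, for small $\gamma$, the set where $|\Delta(\xi)|<\gamma$ has relative measure $O(\gamma/r)$ in the real cube of radius $r/4$. The same holds for the functions $\sum_j\ell_j\mu_j(\xi)+q$, with $\ell\ne0$ and $q\in\Z$.

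Put $\gamma=r^{10}$ and $N=\log^3(r^{-11})$. Only the divisors with $|n-n'|=O(N)$ can be small. We first remove the sets
\[
\Big|\sum_j\ell_j\mu_j(\xi)+q\Big|<\gamma^{1/8},\qquad0<|\ell|\le N,\quad q\in\Z .
\]
By the last bound in \eqref{close}, on the remaining set $|\Delta|\ge\gamma$ whenever $|n|,|n'|\ge C''\gamma^{-1/2}$, for a suitable $C''$. For each of the other $O(N^{|S'|+1}\gamma^{-1/2})$ divisors we remove the set where $|\Delta|<\gamma$.

The total relative measure removed is $O(N^{|S'|+1}\gamma^{1/8}/r)$, which tends to zero with $r$. Let $\xi'$ be any remaining point. On $\mathbb D(\xi',r^{11})$ the divisors vary by $O(Nr^{11})$, and the assertion follows.
\end{proof}

\subsection{Conclusion of the proof}

We iterate on shrinking complex neighbourhoods in the parameter space, as in the classical KAM theorem \cite{Po01}. Let $K_1$ be a large absolute constant, fixed below, and put
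\[
r=r_0=\alpha^{1/K_1},\qquad r_{k+1}=r_k^{11},\qquad\delta_k=\frac1{\log(1/r_k)},\qquad N_k=\log^3(1/r_k).
\]
Fix $\rho'<\rho_2<\rho_1<\rho$. In what follows $r$ is small.

\smallskip\noindent{\sc Moving the given torus.}
For $\xi\in\mathbb D(0,r)$ consider the datum $\gu+\sum_\nu\xi_\nu\gt_\nu$, with the frame and the normal form of $\gu$. In width $\rho_1$ we have
\[
\cF=O(r^2),\qquad R=\sum_\nu\xi_\nu\hat R[\gt_\nu]+O(r^2).
\]
This is an approximate torus on $S$, with $S^\sharp=\emptyset$, bounded size and error $r^{9/10}$.

We apply Lemma \ref{step} a number of times which depends only on $K_1$. We take $\delta$ independent of $r$ and so small that the final width is at least $\rho_2$. We take for $N$ a multiple of $\log(1/r)$ so large that $e^{-\delta N}\le r^{2K_1}$. By item 2 of Definition \ref{regular} we may take $\gamma=r^{\eta}$ with $\eta$ as small as we wish, so that $\Gamma\le r^{-1/10}$.

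The first step reduces the error to $r^{17/10}$, and each later step replaces $\epsilon$ with $\epsilon^{3/2}$. The divisors change by $O(Nr^{4/5})$ altogether, so \eqref{hyp} persists. We stop when the error is at most $r^{2K_1}=\alpha^2$.

At the first step $\cF=O(r^2)$. Hence the estimates of Lemma \ref{step} give, uniformly in $n\in\N$,
\[
\mu_n(\xi)=\mu_n+\sum_\nu\xi_\nu\hat\mu_n[\gt_\nu]+O(r^{3/2}).
\]
By the Cauchy estimates, \eqref{close} holds on $\mathbb D(0,r/2)$, with $O(r^{1/2})$ in place of $\eta_0$ and with $C'$ independent of $r$.

\smallskip\noindent{\sc Exciting the new modes.}
Lemma \ref{select} gives a polydisc $\mathbb D_1=\mathbb D(\xi_1,r_1)$ on which the divisors of $S'$ with $|\ell|\le N_1$ are at least $2r_1$. There we apply Lemma \ref{excite} with $(\gamma,\delta,N)=(r_1,\delta_1,N_1)$. Note that $e^{-\delta_kN_k}$ is smaller than any fixed power of $r_k$.

We have $\Gamma\le r_1^{-C_1}$ with $C_1$ absolute. We obtain a holomorphic family of approximate tori on $S'$, of size $r_1^{-C_1}$ and error $r_1^{-C_1}\alpha$.

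For tori of size $2r_1^{-C_1}$ and for $(\gamma,\delta,N)=(r_k,\delta_k,N_k)$, $k\geq1$, one has $\Gamma\le r_k^{-C_2}$ with $C_2$ absolute. We now fix
\[
K_0=2C_2+3,\qquad K_1=11(K_0+C_1).
\]
The error on $\mathbb D_1$ is then $r_1^{K_0}$.

\smallskip\noindent{\sc The iteration.}
Suppose that on $\mathbb D_k=\mathbb D(\xi_k,r_k)$ we have a family with error $r_k^{K_0}$, which satisfies \eqref{close}, and whose divisors with $|\ell|\le N_k$ are at least $2r_k$. Then $|\mathrm{Im}\,\om|=O(r_k)$.

We apply Lemma \ref{step} six times, with $(\gamma,\delta,N)=(r_k,\delta_k,N_k)$. Each time $\epsilon$ is replaced with $\epsilon^{3/2}$. Since $(3/2)^6>11$, the final error is at most $r_{k+1}^{K_0}$. The size, the frequencies, the frame and the normal form change by $O(r_k^3)$, so \eqref{hyp} persists. The rest of the datum, and $W$, change by $O(\alpha r_k^3)$.

On $\mathbb D(\xi_k,r_k/2)$ the derivatives with respect to $\xi$ change by $O(r_k^2)$. These changes have a small sum over $k$, so \eqref{close} persists. Lemma \ref{select} then gives $\mathbb D_{k+1}\subset\mathbb D(\xi_k,r_k/2)$, which closes the induction. The total loss of width is $O(\sum_k\delta_k)<\rho_2-\rho'$.

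\smallskip\noindent{\sc The limit.}
The polydiscs shrink to a real point $\xi_\infty$. At this point the data, the frames and the normal forms converge in width $\rho'$. Let $\gu'$ be the limit datum. The identity \eqref{conj} and its counterpart for $\Phi^{-1}$ pass to the limit entry by entry, and they show that the commutators of the limit frame with $\lambda$ are bounded. Thus item 1 of Definition \ref{regular} holds.

The limit divisors with $|\ell|\le N_k$ are at least $r_k$. For $N_{k-1}<|\ell|\le N_k$ this is at least $\exp(-11|\ell|^{1/3})$, which gives item 2.

The derivatives of the data with respect to $\xi_\nu$ converge at $\xi_\infty$, and those of $\cF$ are $O(r_k^{K_0-1})$. So the limits are tangent vectors at $\gu'$. The frequency components of the first $|S'|$ of them form a matrix close to the identity, which gives item 3. By construction $\gu'\to\gu$ and $\om'_j\to\mu_j$ as $\alpha\to0$.

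Finally let $S=\emptyset$, $\gu=\bar\gu$ and $\Phi=1$. Let $\gu^0$ be the datum at $\xi_\infty$ to which Lemma \ref{excite} was applied. The estimates above give
\[
W(\gu')=W(\gu^0)+\alpha\,dW(\gu^0)\hu+o(\alpha).
\]
The datum $\gu^0$ does not depend on $\f$, so its pressure is a constant $p_*$ and its velocity is zero. Therefore $\hat p=-\sigma^{-2}\del_xz'$ and $\hat u=\del_tz'$, where $z'=\sigma^{1/2}w[\hu]$. As $\alpha\to0$ the frame of $\gu^0$ tends to the identity, and
\[
w[\hu]\to\sum_{j\in S_0}\sqrt2\,b_j\lambda_j^{-1}\cos\f_j\,\chi_j .
\]
The convergence holds in $H^1$, and then in $H^2$ by the equation. Since $\bar\sigma^{1/2}\chi_j$ is proportional to $U_j\circ\bar x$, a suitable choice of the $b_j$ gives \eqref{lead}. \qed

\section{Proof of Proposition \ref{pick}}\label{choice}

In this section a regular torus is fixed, and all constants may depend on it. The operators $\Phi^{\pm1}-1$ and $D\Phi$ are Hilbert-Schmidt, with summable Fourier coefficients. Hence they and their adjoints send $\be_n$ to vectors that tend to zero as $n\to\infty$, uniformly for real $\f$.

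\subsection{Asymptotics of the normal frequencies}

\begin{lemma}\label{asym}
There is a constant $m_2$ such that $\mu_n=n+m/n+m_2/n^2+O(n^{-3})$ as $n\to+\infty$.
\end{lemma}

\begin{proof}
We construct an approximate Floquet solution. Put $\mu=n+\beta$, with $\beta=m_1/n+m_2/n^2$, and
\[
\phi=A^+e^{\ii ny}-A^-e^{-\ii ny},\qquad A^\pm=1+\frac{A_1^\pm(\f,y)}n+\frac{A_2^\pm(\f,y)}{n^2}.
\]
The operator $(D+\ii\mu)^2-\del_y^2+V$ sends $A^\pm e^{\pm\ii ny}$ to $e^{\pm\ii ny}$ times
\[
2\ii n(D+\ii\beta\mp\del_y)A^\pm+\big((D+\ii\beta)^2-\del_y^2+V\big)A^\pm .
\]
This is $O(n^{-2})$, and $\phi$ vanishes at both ends, provided that for $k=1,2$
\[
(D\mp\del_y)A_k^\pm+\ii m_k=F_k^\pm,\qquad A_k^+=A_k^-\ \text{ at }y=0,\pi,
\]
where
\[
F_1^\pm=\tfrac\ii2V,\qquad F_2^\pm=-\ii m_1A_1^\pm+\tfrac\ii2\cL A_1^\pm .
\]
We solve these equations for each Fourier mode. For $\ell\neq0$, the condition at $y=\pi$ determines the common value at $y=0$ after a division by $\sin(\pi\om\cdot\ell)$. For $\ell=0$ it determines $m_k=\frac1{2\pi\ii}\int_0^\pi\avg{F_k^++F_k^-}\,dy$. In particular $m_1=m$. By item 2 of Definition \ref{regular}, the $A^\pm_k$ are analytic in $\f$ and smooth in $y$.

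The vector $X=n^{-1}(\Lambda\phi,(D+\ii\mu)\phi)$ is a fixed non-zero multiple of $\be_n$, up to $O(1/n)$. It satisfies $(D+\ii\mu-\cA)X=O(n^{-3})$. Applying $\Phi^{-1}$ and averaging the $n$-th component, we get
\[
(\mu-\mu_n)\avg{(\Phi^{-1}X)_n}=O(n^{-3}).
\]
The average is bounded away from zero for large $n$, and the lemma follows.
\end{proof}

\begin{lemma}\label{asym2}
If a tangent vector has $\hat\om=0$, then $n\hat\mu_n\to\hat m$ as $n\to+\infty$.
\end{lemma}

\begin{proof}
Put $\phi_n=\Lambda^{-1}(\Phi\be_n)^1$. By \eqref{conj},
\begin{equation}\label{floq}
(D+\ii\mu_n)\phi_n=(\Phi\be_n)^2,\qquad\big((D+\ii\mu_n)^2-\del_y^2+V\big)\phi_n=0 .
\end{equation}
In $L^2$ we have $D\phi_n\to0$ and $(\Phi\be_n)^2=\ii\chi_n/\sqrt2+o(1)$. Hence $\mu_n\phi_n=\chi_n/\sqrt2+o(1)$.

Now $\hat K\Phi\be_n=(0,-\hat V\phi_n)$ and $(\Phi^{-1})^*\be_n=\be_n+o(1)$. So \eqref{muhat} gives
\[
\mu_n\hat\mu_n=\frac12\int_0^\pi\avg{\hat V}\chi_n^2\,dy+o(1),
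\]
and $\chi_n^2$ converges weakly to $1/\pi$.
\end{proof}

\subsection{Variations concentrated at the wall}

\begin{lemma}\label{wall}
For every $I\in\N$ there is a tangent vector with $\hat\mu_1=\dots=\hat\mu_I=0$ and $\hat m=1$.
\end{lemma}

\begin{proof}
We must show that $\hat m$ is not a linear combination of $\hat\mu_1,\dots,\hat\mu_I$. It is enough to find a sequence of tangent vectors along which each $\hat\mu_n$ tends to zero, while $\hat m$ has a non-zero limit.

Take the variation $\hat s=q_k$ of the profile, where $q_k(x)=k^{-1}e^{-kx}$. By \eqref{sector} and the algebra property, in every width smaller than $\rho$,
\[
\|e^{-kx(\cdot,y)}\|\le e^{-k\bar x(y)/2}\le e^{-cky}.
\]
Linearize \eqref{semi} with respect to the profile. The source term contains only $q_k(x)$ and $q_k'(x)$, so it is $O(1/k)$ in $\cH(L^1)$. The Cauchy data change by $O(q_k(0))=O(1/k)$. By Remark \ref{L1}, the variations of $Z$ and $Z_\pm$ are $O(1/k)$. So are those of $W$ and of $\cF$.

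By Remark \ref{exact} we can add a variation of $(f,g,\kappa,\om)$ of size $O(1/k)$ and obtain a tangent vector. Along it $\hat\om$, $\hat Z$ and $\hat Z_\pm$ are $O(1/k)$.

The potential \eqref{V}, on the other hand, contains the second derivative of the profile. For real $\f$,
\begin{equation}\label{layer}
\hat V=\tfrac12H_s\,ke^{-kx}\big((Dx)^2-x_y^2\big)+O(e^{-cky})+O(1/k).
\end{equation}
At $y=0$ we have $x=Dx=0$. Therefore
\[
\hat m\to-\frac1{4\pi}\avg{H_s\,x_y}\big|_{y=0}\ne0\qquad\text{as }k\to\infty .
\]

Now fix $n$. If $n\in S$, then $\hat\mu_n=\hat\om_n\to0$. If $n\notin S$, the second equation in \eqref{floq} shows that $\phi_n(\f,\cdot)$ is bounded in $H^2\cap H^1_0$. Hence $|\phi_n|\le C_ny$, and \eqref{layer} gives $\|\hat V\phi_n\|_{L^2}=O(k^{-1/2})$. By \eqref{muhat}, $\hat\mu_n\to0$.
\end{proof}

\subsection{Conclusion of the proof}

For $n\notin\pm S$ write $\mu_n=n+\beta_n$, so that $\beta_{-n}=-\beta_n$. Choose tangent vectors $\gt_j$, $j\in S$, dual to the functionals $\hat\om_j$. Recall that $m\neq0$. By Lemma \ref{asym} we can fix $I_1$, larger than all the elements of $S$, such that for $n>I_1$:
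\begin{itemize}
\item[(a)] $\beta_n$ has the sign of $m$, $|\beta_n|<\frac14$, and $|\beta_n|$ is strictly decreasing;
\item[(b)] $|\hat\mu_n[\gt_j]|<\frac14$ for all $j\in S$.
\end{itemize}

Let $I>I_1$ be large, and let $\gt$ be the tangent vector of Lemma \ref{wall}. By Lemma \ref{asym2}, the sequence $|\hat\mu_n[\gt]|$, $n\in\N$, tends to zero and is not identically zero. So it attains its maximum at finitely many indices, all larger than $I$. We define $j_*$ to be \emph{the largest of them}.

The vectors $\gt_j$ and $\gt$ show that the functionals $\hat\mu_j$, $j\in S'=S\cup\{j_*\}$, are independent. Suppose that a divisor of $S'$ has $\Delta=0$ and $\hat\Delta=0$. After changing signs and renaming the indices, we can write it as
\[
\Delta=q\mu_{j_*}+\om\cdot\ell+\mu_n+\mu_{n'},\qquad q\ge0,\quad\ell\in\Z^S,\quad n,n'\notin\pm S',\quad|n|\le|n'| .
\]
Evaluating $\hat\Delta$ on $\gt$ gives $q\,\hat\mu_{j_*}[\gt]=-\hat\mu_n[\gt]-\hat\mu_{n'}[\gt]$. By maximality, $q\le2$. Evaluating it on $\gt_j$ gives
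\begin{equation}\label{ell}
\ell_j=-q\,\hat\mu_{j_*}[\gt_j]-\hat\mu_n[\gt_j]-\hat\mu_{n'}[\gt_j].
\end{equation}
So $\ell$ belongs to a finite set which does not depend on $I$. Moreover, by (b), $\ell=0$ if $|n|>I_1$. We distinguish four cases.

\smallskip\noindent{\sc Case $q=0$, or $q=1$ and $n=0$.}
Then $\Delta$ is a divisor of $S$, and it does not vanish by Definition \ref{regular}.

\smallskip\noindent{\sc Case $q=2$.}
The maximum must be attained also at $|n|$ and at $|n'|$. Hence $I<|n|\le|n'|<j_*$ and $\ell=0$. By (a), $2\mu_{j_*}>|\mu_n|+|\mu_{n'}|$, so $\Delta\ne0$.

\smallskip\noindent{\sc Case $q=1$ and $|n|>I_1$.}
Here $\ell=0$. By (a), the equation $\Delta=0$ splits into
\[
j_*+n+n'=0,\qquad\beta_{j_*}+\beta_n+\beta_{n'}=0 .
\]
Two of the three indices have the same sign. Call their absolute values $n_1$ and $n_2$. Then $\beta_{n_1+n_2}=\beta_{n_1}+\beta_{n_2}$, which contradicts (a).

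\smallskip\noindent{\sc Case $q=1$ and $0<|n|\le I_1$.}
The number $c=\om\cdot\ell+\mu_n$ belongs to a finite set which does not depend on $I$, and
\[
c+(j_*+n')+(\beta_{j_*}+\beta_{n'})=0 .
\]
So $|n'|\ge j_*-C$, and $\beta_{j_*}+\beta_{n'}$ is arbitrarily small when $I$ is large. For large $I$ this forces $c\in\Z$ and $\beta_{j_*}+\beta_{n'}=0$. By (a) we get $n'=-j_*$, which is excluded.

\smallskip
All the cases lead to a contradiction, so $S'$ is non-degenerate. Since $j_*>I$, the proof is complete. \qed

\appendix

\section{Technical Lemmata}\label{app}

\begin{proof}[Proof of Lemma \ref{side}]
Let $\mathcal Q(Z,Z_+,Z_-)$ be the right-hand side of \eqref{semi}. We regard $Z$, $Z_+$, $Z_-$ as independent unknowns and solve
\begin{equation}\label{first}
\del_yZ=\tfrac12(Z_+-Z_-),\qquad\del_yZ_\pm=\pm DZ_\pm\mp\mathcal Q,
\end{equation}
with $Z=(0,\bar p+f)$ and $Z_\pm=(\pm(\kappa+Dg)/\sigma,\,Df)$ at $y=0$. For $A\ge0$ consider the norm
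\[
|||F|||_A=\sum_\ell\sup_{0\le y\le\pi}|F_\ell(y)|\,e^{(\rho-3\delta y)|\ell|-Ay}.
\]
It satisfies $|||F_1F_2|||_A\le|||F_1|||_0\,|||F_2|||_A$. Since $|e^{\pm\ii\om\cdot\ell y}|\le e^{3\delta|\ell|y}$, the operators
\[
F\mapsto\int_0^yF(y')\,dy',\qquad F\mapsto\int_0^ye^{\pm(y-y')D}F(y')\,dy'
\]
have norm at most $1/A$.

Expand $\mathcal Q$ in a Taylor series around the quiet solution. On a fixed $|||\cdot|||_0$-ball around that solution, and for $s$ near $\bar s$, the map $\mathcal Q$ is Lipschitz for $|||\cdot|||_A$, with a constant independent of $A$, $S$, $\rho$, $\delta$. We fix $A$ large and then $r_*$ small. The Duhamel form of \eqref{first} is then a contraction, and its fixed point is $O(\|\gu-\bar\gu\|_\rho)$-close to the quiet solution. The Picard iterates are bounded and have holomorphic Fourier coefficients. Hence the solution is a holomorphic function of $\gu$ with values in $\cH_{\rho-10\delta}(C^0)$.

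By \eqref{first}, $\frac12(Z_++Z_-)-DZ$ does not depend on $y$, and it vanishes at $y=0$. So $Z_\pm=\del_\pm Z$, and \eqref{semi} holds. Equivalently, $D(\sigma DZ)=\del_y(\sigma Z_y)$. We define
\[
\tilde t=g+\int_0^y\sigma Dx,\qquad u=-\int_0^y\sigma Dp,\qquad z=\int_0^y(u\,\tilde t_y+v\,x_y).
\]
The functions $\kappa+D\tilde t-\sigma x_y$, $Du+\sigma p_y$ and $Dz-u(\kappa+D\tilde t)-vDx$ have zero $y$-derivative and vanish at $y=0$. This gives \eqref{lewy}.

The equations \eqref{lewy} express $DW$ and $\del_yW$ in terms of $Z$, $Z_\pm$ and $u$, which gives their bounds. Higher $y$-derivatives are estimated from \eqref{first}, at the cost of a further loss $\delta$ of width. Reality and the parities follow from uniqueness.
\end{proof}

\begin{rmk}\label{L1}
Let $\om$ be real, and consider the linearization of \eqref{first} with a source term. The integral operators above map $\cH(L^1)$ to $\cH(C^0)$. So the same argument bounds the solution in $\cH(C^0)$ by its initial values and by the norm of the source in $\cH(L^1)$.
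\end{rmk}

\begin{proof}[Proof of Lemma \ref{good}]
The identities in $(i)$ and $(ii)$ are holomorphic in the datum, so it suffices to prove them for real data.

$(i)$ As a function of $(t,x)$, the position satisfies $z_t=u$, $z_x=v$ and $z_{tt}+p_x=0$. Consider a family of solutions of \eqref{lewy} with the same profile, and let a prime denote the variation at fixed $(t,x)$. Then $z'_x=-\sigma^2p'$ and
\[
z'_{tt}-(\sigma^{-2}z'_x)_x=0 .
\]
By \eqref{lewy}, for every function $\phi$,
\[
(\phi_t^2-\sigma^{-2}\phi_x^2)\,dt\wedge dx=\sigma^{-1}(\phi_\tau^2-\phi_y^2)\,d\tau\wedge dy .
\]
Hence $(\sigma^{-1}z'_\tau)_\tau=(\sigma^{-1}z'_y)_y$, that is, $\del_\tau^2-\del_y^2+V$ annihilates $\sigma^{-1/2}z'$.

If $\hat\kappa=0$, the variation of the solution at fixed $(\tau,y)$ is $\hat W+\tau\,\hat\om\cdot\del_\f W$. Therefore $\sigma^{-1/2}z'=w+\tau\,\hat\om\cdot\psi$. For the translations, which have $\hat\om=0$, this gives $\cL\psi_j=0$. The equation for $w$ follows.

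At $y=0$ we have $z'=0$ and $t_y=0$, so $z'_y=-\sigma^2p'x_y$. There $p_t=Df/(\kappa+Dg)$, and the part of $p'$ which does not contain the factor $\tau$ is $\hat f-p_t\,\hat g$. This proves \eqref{wdata}.

$(ii)$ The system \eqref{lewy} and the line $y=0$ are invariant under the changes of variables
\[
\tau\pm y\mapsto\tau\pm y+\varepsilon\,\zeta\big(\f_0+\om(\tau\pm y)\big),\qquad(\tau,y)\mapsto(1+\varepsilon c)(\tau,y).
\]
The first changes $f$ and $g$. The second multiplies $\kappa$ and $\om$ by $1+\varepsilon c$. Differentiating at $\varepsilon=0$ we obtain the stated variation of the datum, and we find that $t,x,z$ vary by the vector field $\zeta^+\del_\tau+(\zeta^-+cy)\del_y$, apart from the terms containing the factor $\tau$. Since $dz=u\,dt+v\,dx$, the good unknown vanishes.

$(iii)$ The Fourier coefficients of $w$ satisfy
\[
w_\ell(y)=\int_0^y\frac{\sin(\om\cdot\ell\,(y-y'))}{\om\cdot\ell}\,(Vw-F)_\ell(y')\,dy' .
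\]
The kernel is bounded by $\pi e^{3\delta|\ell|(y-y')}$. The norm $|||\cdot|||_A$, with $\rho-11\delta$ in place of $\rho$, then gives the bound in $\cH_{\rho-21\delta}(C^0)$. The equation $w_{yy}=D^2w+Vw-F$ gives the bound in $H^2$.
\end{proof}

\begin{thebibliography}{99}
{\small

\bibitem{Al} S. Alinhac, \textit{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations 14 (1989), 173--230.

\bibitem{BBM} P. Baldi, M. Berti, R. Montalto, \textit{KAM for quasi-linear and fully nonlinear forced perturbations of Airy equation}, Math. Ann. 359 (2014), 471--536.

\bibitem{BGR} J. Bernier, B. Gr\'ebert, T. Robert, \textit{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.

\bibitem{BP} J. Bernier, M. Procesi, \textit{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.

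\bibitem{BBP} M. Berti, L. Biasco, M. Procesi, \textit{KAM for reversible derivative wave equations}, Arch. Ration. Mech. Anal. 212 (2014), 905--955.

\bibitem{BB} M. Berti, P. Bolle, \textit{A Nash-Moser approach to KAM theory}, Fields Inst. Commun. 75 (2015), 255--284.

\bibitem{BFPT} M. Berti, R. Feola, M. Procesi, S. Terracina, \textit{Reducibility of Klein-Gordon equations with maximal order perturbations}, arXiv:2402.11377.

\bibitem{B96} J. Bourgain, \textit{Construction of approximative and almost periodic solutions of perturbed linear Schr\"odinger and wave equations}, Geom. Funct. Anal. 6 (1996), 201--230.

\bibitem{B05} J. Bourgain, \textit{On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. 229 (2005), 62--94.

\bibitem{CY} H. Cong, X. Yuan, \textit{The existence of full dimensional invariant tori for 1-dimensional nonlinear wave equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 38 (2021), 759--786.

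\bibitem{CMP} L. Corsi, R. Montalto, M. Procesi, \textit{Almost-periodic response solutions for a forced quasi-linear Airy equation}, J. Dynam. Differential Equations 33 (2021), 1231--1267.

\bibitem{GL} J. Glimm, P. D. Lax, \textit{Decay of solutions of systems of nonlinear hyperbolic conservation laws}, Mem. Amer. Math. Soc. 101 (1970).

\bibitem{Hu} G. Huang, \textit{Infinite-dimensional invariant tori for generalized Benjamin-Ono equations on the circle}, arXiv:2612.03140.

\bibitem{K} S. Kuksin, \textit{Hamiltonian perturbations of infinite-dimensional linear systems with imaginary spectrum}, Funktsional. Anal. i Prilozhen. 21 (1987), 22--37.

\bibitem{Lax} P. D. Lax, \textit{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964), 611--613.

\bibitem{Le} H. Lewy, \textit{\"Uber das Anfangswertproblem einer hyperbolischen nichtlinearen partiellen Differentialgleichung zweiter Ordnung mit zwei unabh\"angigen Ver\"anderlichen}, Math. Ann. 98 (1928), 179--191.

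\bibitem{MRS} A. Majda, R. Rosales, M. Schonbek, \textit{A canonical system of integrodifferential equations arising in resonant nonlinear acoustics}, Stud. Appl. Math. 79 (1988), 205--262.

\bibitem{MP} R. Montalto, M. Procesi, \textit{Linear Schr\"odinger equation with an almost periodic potential}, SIAM J. Math. Anal. 53 (2021), 386--434.

\bibitem{Pe} R. Pego, \textit{Some explicit resonating waves in weakly nonlinear gas dynamics}, Stud. Appl. Math. 79 (1988), 263--270.

\bibitem{Po01} J. P\"oschel, \textit{A lecture on the classical KAM theorem}, Proc. Sympos. Pure Math. 69 (2001), 707--732.

\bibitem{Po} J. P\"oschel, \textit{On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation}, Ergodic Theory Dynam. Systems 22 (2002), 1537--1549.

\bibitem{PT} J. P\"oschel, E. Trubowitz, \textit{Inverse Spectral Theory}, Academic Press, 1987.

\bibitem{SR} M. Shefter, R. Rosales, \textit{Quasiperiodic solutions in weakly nonlinear gas dynamics. Part I}, Stud. Appl. Math. 103 (1999), 279--337.

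\bibitem{TY} B. Temple, R. Young, \textit{Time-periodic solutions of the compressible Euler equations and the nonlinear theory of sound}, arXiv:2406.00200.

\bibitem{W} C. E. Wayne, \textit{Periodic and quasi-periodic solutions of nonlinear wave equations via KAM theory}, Comm. Math. Phys. 127 (1990), 479--528.

\bibitem{WY1} Y. Wu, X. Yuan, \textit{On the construction of almost periodic solutions for the derivative nonlinear Schr\"odinger equation}, arXiv:2604.23202.

\bibitem{WY2} Y. Wu, X. Yuan, \textit{Infinite-dimensional invariant tori for the perturbed modified KdV equation}, arXiv:2611.24652.

}
\end{thebibliography}

\end{document}
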